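\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb, amsfonts, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rsc}{\rho_{\mathrm{sc}}}
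\newcommand{\condA}{\textbf{(A)}}

\begin{document}

\title{Optimal invertibility of symmetric random matrices\\ with finite variance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be an $n\times n$ symmetric random matrix with independent, uniformly anti-concentrated entries and $\E\|A\|_\HS^2=O(n^2)$. We prove that $A$ has an eigenvalue within $\e n^{-1/2}$ of a given point $z=O(\sqrt n)$ with probability at most $C\e+2e^{-cn}$. This replaces Vershynin's bound $C\e^{1/9}+2e^{-n^c}$ by the optimal one, and removes the subgaussian, centering and identical distribution hypotheses from a theorem of Campos, Jenssen, Michelen and Sahasrabudhe. For Wigner matrices with a finite moment of some order greater than two, we also find the sharp constant. At $z=0$ it is $2/\pi+o(1)$, which yields the Spielman--Teng inequality for symmetric matrices.
\end{abstract}

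\tableofcontents

\section{Introduction}

\subsection{Invertibility problem}

Most eigenvalues $\lambda_k(H)$ of an $n\times n$ symmetric random matrix with entries of unit size lie in an interval of length $O(\sqrt n)$. So a given point $z$ should typically be at distance at least of order $n^{-1/2}$ from the spectrum. The invertibility problem asks for the lower tail of this distance,
$$
\P\Big\{\min_k|\lambda_k(H)-z|\le \e n^{-1/2}\Big\}.
$$
For $\e=0$ this is the probability that $H-z$ is singular. For constant $\e$ it controls the size of $\|(H-z)^{-1}\|$.

The analogous problem without symmetry is well understood. Rudelson and Vershynin \cite{RV} proved that a matrix with iid subgaussian entries satisfies $\P\{s_{\min}\le\e n^{-1/2}\}\le C\e+2e^{-cn}$. After the works \cite{RT,Livshyts}, Livshyts, Tikhomirov and Vershynin \cite{LTV} obtained this for all matrices with independent, uniformly anti-concentrated entries and expected squared Hilbert--Schmidt norm $O(n^2)$. Spielman and Teng conjectured that $C=1$ for sign matrices; see \cite{SSS} for $C=1+o(1)$ and the preprints \cite{HC,Gong} for the conjecture itself.

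For symmetric matrices, asymptotic non-singularity is due to Costello, Tao and Vu \cite{CTV}. Vershynin \cite{V} considered iid above-diagonal entries with zero mean, unit variance and finite fourth moment, and showed that for every $z\in\R$,
\begin{equation}\label{old}
\P\Big\{\min_k|\lambda_k(H)-z|\le \e n^{-1/2}\text{ and }\|H\|\le K\sqrt n\Big\}\le C\e^{1/9}+2e^{-n^c}.
\end{equation}
For subgaussian entries and $z=0$ this was improved by Jain, Sah and Sawhney \cite{JSS}, and then by Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS1,CJMS2}, who reached $C\e+e^{-cn}$. Two questions remained. Does the optimal bound hold for heavy tails and for general shifts? What is the constant $C$? We answer both.

\subsection{Main result}

The L\'evy concentration function of a random variable $\xi$ is $\LL(\xi,r)=\sup_u\P\{|\xi-u|\le r\}$. Our assumption is the symmetric counterpart of the one in \cite{LTV}. It has parameters $p\in(0,1)$ and $K\ge1$.

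\begin{itemize}
\item[\condA] $A=(a_{ij})$ is an $n\times n$ real symmetric matrix whose entries on and above the diagonal are independent, and
$$
\LL(a_{ij},1)\le1-p\quad(i<j),\qquad \E\|A\|_\HS^2\le Kn^2 .
$$
\end{itemize}

\begin{theorem}[Main]\label{main}
Let $A$ satisfy \condA. Then for all $|z|\le K\sqrt n$ and $\e\ge0$,
$$
\P\Big\{\min_k|\lambda_k(A)-z|\le\e n^{-1/2}\Big\}\le C\e+2e^{-cn},
$$
where $C,c>0$ depend only on $p$ and $K$.
\end{theorem}

The entries need not be centered or identically distributed, and nothing is assumed about the spectral norm. After scaling, the theorem applies to $H+F$, where $H$ is a Wigner matrix with finite variance and $F$ is any fixed symmetric matrix with $\|F\|_\HS=O(n)$. In particular it covers adjacency matrices of dense random graphs. In the setting of \eqref{old} it gives the following.

\begin{corollary}[Iid entries]\label{cor}
Let $H$ be symmetric, with above-diagonal entries that are iid copies of a random variable $\xi$ of zero mean and unit variance. Let the diagonal be arbitrary and independent of these entries. Then for all $K>0$, $z\in\R$ and $\e\ge0$,
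$$
\P\Big\{\min_k|\lambda_k(H)-z|\le \e n^{-1/2}\text{ and }\|H\|\le K\sqrt n\Big\}\le C\e+2e^{-cn}.
$$
Here $C,c>0$ depend only on $K$ and the law of $\xi$. If $\E\xi^4<\infty$, they depend only on $K$ and $\E\xi^4$.
\end{corollary}

\begin{remark}[Optimality]
The term $C\e$ is necessary by Theorem~\ref{sharp} below. The term $e^{-cn}$ is necessary since two rows of a symmetric sign matrix coincide with probability at least $2^{-n}$.

Neither size restriction in Theorem~\ref{main} can be dropped. Let $H$ be a symmetric sign matrix with zero diagonal, written as
$H=\left(\begin{smallmatrix}0&X^*\\X&B\end{smallmatrix}\right)$; note that $2H$ satisfies \condA.
For every realization, $H+\diag(0,L,\dots,L)$ has an eigenvalue tending to $0$ as $L\to\infty$, as the test vector $(1,-(B+L)^{-1}X)$ shows. So some bound on the entries is needed.
Next, the top eigenvalue $\lambda\ge n$ of $H+\diag(n,0,\dots,0)$ solves $\lambda=n+\ip{(\lambda-B)^{-1}X}{X}$. With probability at least $1/2$ one has $\|B\|=O(\sqrt n)$ and $\ip{BX}{X}=O(n)$, and then expanding the resolvent gives $\lambda=n+1+O(1/n)$. So the conclusion fails at $z=n+1$.
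\end{remark}

\subsection{The sharp constant}

Let $\rsc(E)=\frac1{2\pi}\sqrt{4-E^2}$ be the semicircle density.

\begin{theorem}[Sharp constant]\label{sharp}
Let $\xi$ have zero mean, unit variance and a finite moment of some order greater than $2$. Let $H$ be the $n\times n$ symmetric matrix whose entries on and above the diagonal are iid copies of $\xi$. Fix $E\in(-2,2)$ and put
$$
P_n(\e)=\P\Big\{\min_k|\lambda_k(H)-E\sqrt n|\le\e n^{-1/2}\Big\}.
$$
Then for all $\e\ge0$,
$$
\big(2\rsc(E)-o(1)\big)\e-C\e^2-2e^{-cn}\le P_n(\e)\le\big(2\rsc(E)+o(1)\big)\e+2e^{-cn}.
$$
Here $C,c>0$ and the quantity $o(1)$, which tends to $0$ as $n\to\infty$, depend on $\xi$ and $E$ but not on $\e$.
\end{theorem}

As far as we know, this is new even for sign matrices. Since $2\rsc(0)=2/\pi<1$, decreasing $c$ gives the Spielman--Teng inequality for symmetric matrices:
$$
\P\{s_{\min}(H)\le\e n^{-1/2}\}\le\e+2e^{-cn}\qquad\text{for all }n\text{ and all }\e\ge0 .
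$$

We do not obtain the best exponent $c$ in either theorem. We also do not know whether finite variance suffices in Theorem~\ref{sharp}. The extra moment is used only to quote Aggarwal's universality theorem \cite{Aggarwal}.

\paragraph{Related results.}
For entries with smooth densities, the bound $C\e$ goes back to Erd\H{o}s, Schlein and Yau \cite{ESY}. Maltsev and Schlein \cite{MS} found the average density of states at all scales for smooth Hermitian ensembles. Aizenman, Peled, Schenker, Shamis and Sodin \cite{APSSS} proved the bound $C\e$ for arbitrary shifts of the GOE. Fixed energy universality \cite{BEYY,Aggarwal} determines the limit of $P_n(\e)$ for fixed $\e$, but its additive error is much larger than $e^{-cn}$.

Within the subgaussian class, Han \cite{Han} studied several bulk energies at once, and Song and Wang \cite{SW} studied gaps and distances for non-identically distributed entries. For exact singularity, Liang, Yu and Yu \cite{LYY} recently proved an exponential bound with no moment assumptions, and the preprint \cite{OpenAI} determines the exponential rate for sign matrices.

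\subsection{Overview of the argument}

\paragraph{Determinants in place of the norm.}
Covering arguments usually need $\|A\|=O(\sqrt n)$, which fails here. In \cite{RT,Livshyts} this is overcome by specially adapted nets. We use volumes instead. If $Ax=u$, then the Gaussian mass of approximate solutions near $x$ is $\det(\Id+A^2/n)^{-1/2}$. Under \condA{} this is at least $C^{-n}$ with exponentially high probability.

\paragraph{Additive structure.}
As in \cite{V}, we show that $A^{-1}u$ has no additive structure (Theorem~\ref{structure}). We measure structure on a block of coordinates, as in \cite{V}, by a least common denominator averaged over the entries, as in \cite{LTV}. To reach exponential scales we use three ideas of Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS1,CJMS2}. The matrix is compared with a lazy matrix supported on two off-diagonal blocks. The vector is treated as random, following Tikhomirov \cite{T}. A small ball event is estimated jointly with the event that a projection is small. We give a short proof of the last estimate (Lemma~\ref{row}), and a greedy selection of rows replaces the second moment and net arguments of those papers.

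\paragraph{Spectral averaging.}
An exponentially small continuous perturbation of the diagonal is harmless. After it, Wegner's formula \cite{Wegner} expresses the mean number of eigenvalues through the density of a quadratic form $\ip{QX}{X}$. Here $Q$ is the resolvent of a minor and $X$ is the removed column. Since eigenvectors are incompressible, only the region $\|QX\|_2\asymp\sqrt n$ matters.

\paragraph{Quadratic forms.}
If $Q$ has one dominant eigenvalue, the density of $\ip{QX}{X}$ can be unbounded near the critical value. In \cite{CJMS2} the spectrum of $Q$ is controlled using the local semicircle law and a bootstrap. Instead we insert a weight that vanishes to second order at $QX=0$. The weighted characteristic function then has a bounded integral, whatever the spectrum of $Q$ (Theorem~\ref{quadratic}). Its proof uses a squaring argument of the kind introduced by G\"otze \cite{Gotze} and used in \cite{CTV,V,CJMS2}.

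\paragraph{The sharp constant.}
The same Fourier bound shows that the mean density of eigenvalues is almost constant on intervals of length $o(n^{-1/2})$, down to exponentially small scales. Universality then identifies its value. Maltsev and Schlein \cite{MS} used this strategy for smooth entries.

\section{Notation and initial reductions}

\subsection{Notation}

Constants $C,c,\ldots>0$ may change from line to line. They depend only on $p$ and $K$ unless we say otherwise. We write $x_I$ for the restriction of $x\in\R^n$ to $I\subseteq[n]$, and $P_E$ for the orthogonal projection onto a subspace $E$. The letter $g$ denotes a standard Gaussian vector independent of everything else. The number of eigenvalues of $A$ in a closed interval $\Delta$ is $N_A(\Delta)$.

\subsection{A substitute for the spectral norm}

\begin{lemma}[Determinant bound]\label{det}
If $A$ satisfies \condA{} and $t>0$, then
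$$\E\det(\Id+tA^2)^{1/2}\le\exp(tKn^2/2).$$
\end{lemma}

\begin{proof}
Let $U_j=\sum_{i\le j}a_{ij}^2$ and $L_j=\sum_{i>j}a_{ij}^2$. Hadamard's inequality gives
$\det(\Id+tA^2)\le\prod_j(1+tU_j)\prod_j(1+tL_j)$.
The $U_j$ are independent, and so are the $L_j$. By the Cauchy--Schwarz inequality, the expectation is at most $\prod_j(1+t\E U_j)^{1/2}(1+t\E L_j)^{1/2}\le\exp(t\E\|A\|_\HS^2/2)$.
\end{proof}

\begin{lemma}[Gaussian smoothing]\label{smoothing}
For a fixed symmetric matrix $A$, a vector $h$ and $\sigma,\tau>0$,
$$
\E\exp\Big(-\frac{\|A(h+\sigma g)\|_2^2}{2\tau^2}\Big)\ge
e^{-\|h\|_2^2/2\sigma^2}\det\Big(\Id+\frac{\sigma^2}{\tau^2}A^2\Big)^{-1/2}.
$$
\end{lemma}

\begin{proof}
For $h=0$ this is an equality. The density of $h+\sigma g$ relative to that of $\sigma g$ is $\exp(\ip xh/\sigma^2-\|h\|_2^2/2\sigma^2)$. Symmetrize in $x$ and use $\cosh\ge1$.
\end{proof}

\subsection{Initial reductions}

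At the cost of enlarging $K$, assumption \condA{} is preserved under three operations: subtracting $z\,\Id$ with $z=O(\sqrt n)$, passing to a principal minor of size $n-1$, and adding independent diagonal entries with bounded second moments. We use this freely. We always assume that $n$ is large. For bounded $n$, and for replacing $Ce^{-cn}$ by $2e^{-cn}$ in the main theorems, it is enough to decrease $c$.

\begin{proof}[Proof of Corollary~\ref{cor} from Theorem~\ref{main}]
We may assume $K\ge1\ge\e$. Condition on the diagonal. The event is empty unless $\max_i|h_{ii}|\le K\sqrt n$ and $|z|\le2K\sqrt n$. Since $\xi$ is not constant, $\LL(\xi,r)\le1-p$ for some $r,p>0$. Then $H/r$ satisfies \condA{} with a larger $K$, and Theorem~\ref{main} applies. If $\E\xi^4<\infty$, the Paley--Zygmund inequality allows $r=1/2$ and a value of $p$ that depends only on $\E\xi^4$.
\end{proof}

\section{Preliminaries: lazy variables and incompressible vectors}

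\subsection{Comparison with a lazy matrix}

For $i\ne j$ let $\bar a_{ij}$ be the difference of two independent copies of $a_{ij}$. Then $\P\{|\bar a_{ij}|>1\}\ge p$. Let $r_{ij}$ have the law of $|\bar a_{ij}|$ conditioned on this event, so that
\begin{equation}\label{r}
r_{ij}\ge1,\qquad \E r_{ij}^2\le 2\E a_{ij}^2/p .
\end{equation}
Independently, let $\eta_{ij}$ equal $\pm1$ with probability $p/4$ each, and $0$ otherwise. Put $\zeta_{ij}=r_{ij}\eta_{ij}$. From $|x|\le(1+|x|^2)/2$ we get
\begin{equation}\label{psi}
|\E e^{ita_{ij}}|\le1-\E\sin^2(t\bar a_{ij}/2)\le1-p\,\E\sin^2(tr_{ij}/2)=\E e^{it\zeta_{ij}} .
\end{equation}
Given $I\subseteq[n]$, let $G=(\zeta_{ij})_{i\notin I,\,j\in I}$ have independent entries. We denote its rows by $\zeta_i\in\R^I$. The next lemma is a form of the comparison in \cite{CJMS1,CJMS2}; see also \cite{LYY}.

\begin{lemma}[Comparison]\label{comparison}
For all $y,u\in\R^n$ and $\tau>0$,
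$$
\E\exp\Big(-\frac{\|Ay-u\|_2^2}{2\tau^2}\Big)\le
\E\exp\Big(-\frac{\|Gy_I\|_2^2+\|G^*y_{I^c}\|_2^2}{2\tau^2}\Big).
$$
\end{lemma}

\begin{proof}
With $w=g/\tau$, the left side equals $\E_w\E_Ae^{i\ip w{Ay-u}}$. For $i\notin I$ and $j\in I$, the coefficient of $a_{ij}$ in $\ip w{Ay}$ is $w_iy_j+w_jy_i$. Bound the characteristic functions of these entries by \eqref{psi}, and those of all other entries by $1$. The result is
$\E_w\E_G\exp\big(i\ip{w_{I^c}}{Gy_I}+i\ip{w_I}{G^*y_{I^c}}\big)$, which is the right side.
\end{proof}

\begin{lemma}[Lazy rows]\label{lazy}
For every $i\notin I$ the following hold.
\begin{enumerate}[(i)]
\item If $y\in\R^I$ and $\|y\|_2\ge1/4$, then $\E e^{-\ip{\zeta_i}y^2/2}\le1-c$.
\item If $E\subseteq\R^I$ is a subspace of dimension $m$, then $\E e^{-\|P_E\zeta_i\|_2^2/2}\le Ce^{-c_2m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on the $r_{ij}$ and write $\zeta_i=T\eta$, where $T$ is diagonal with entries at least $1$.

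(i) The variable $\ip\eta{Ty}$ has second moment $\frac p2\|Ty\|_2^2\ge p/32$ and fourth moment at most $3\|Ty\|_2^4$. Apply the Paley--Zygmund inequality.

(ii) Let $P$ be the orthogonal projection onto $TE$. Since $\|Tv\|_2\ge\|v\|_2$,
$$
\|P_E\zeta_i\|_2=\sup_{v\in E,\,\|v\|_2\le1}\ip{Tv}\eta\ge\|P\eta\|_2 .
$$
We have $\E\|P\eta\|_2^2=pm/2$. The Hanson--Wright inequality \cite{HW} bounds the probability that $\|P\eta\|_2^2$ deviates from its mean by $t$ by $2\exp(-c\min(t^2/m,t))$. Take $t=pm/4$.
\end{proof}

\subsection{Compressible and incompressible vectors}

Let $c_0,c_1\in(0,1)$. Following \cite{RV}, a vector is \emph{sparse} if it has at most $c_0n$ non-zero coordinates. A unit vector is \emph{compressible} if its distance to some sparse vector is at most $c_1$, and \emph{incompressible} otherwise.

\begin{lemma}[\cite{RV}, Lemma~3.4]\label{spread}
An incompressible unit vector $v$ has at least $\frac12c_0c_1^2n$ coordinates with $c_1^2/2\le nv_k^2\le1/c_0$.
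\end{lemma}

\section{Invertibility for compressible vectors}

\begin{proposition}[Compressible vectors]\label{comp}
Let $A$ satisfy \condA. There are $c_0,c_1,c>0$ such that for every $u\in\R^n$ the following holds with probability at least $1-Ce^{-cn}$. If $1\le\|x\|_2\le2$ and $\|Ax-u\|_2\le c\sqrt n$, then $x/\|x\|_2$ is incompressible.
\end{proposition}

\begin{proof}
Let $F(y)=\exp(-\|Ay-u\|_2^2/2)$. If $\|y\|_2\ge1/2$, let $I$ index the $\lceil n/2\rceil$ largest coordinates of $y$ in absolute value. Then $\|y_I\|_2\ge1/4$, so Lemmas~\ref{comparison} and \ref{lazy}(i) give $\E F(y)\le e^{-c'n}$ for some $c'\in(0,1)$.

Put $\sigma=a/\sqrt n$ and $\Phi(y)=\E_gF(y+\sigma g)$. Choose the constant $a$ so small that $\P\{\sigma\|g\|_2>1/4\}\le e^{-n}$ and $a^2K\le c'/8$. Then
\begin{equation}\label{Phi}
\E\Phi(y)\le2e^{-c'n}\qquad\text{whenever }\|y\|_2\ge3/4 .
\end{equation}
By Lemma~\ref{det}, the event $\DD=\{\det(\Id+2\sigma^2A^2)^{1/2}\le e^{c'n/4}\}$ fails with probability at most $e^{-c'n/8}$.

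The sparse vectors of norm at most $2$ have a $c_1$-net $\NN$ with $|\NN|\le(6e/c_0c_1)^{c_0n}$. Suppose that $\DD$ holds and that $x$ violates the conclusion. Then $\|y-x\|_2\le3c_1$ for some $y\in\NN$, and $\|y\|_2\ge3/4$ if $c_1\le1/12$. We have
$$
F(y+\sigma g)\ge\exp\big(-\|Ax-u\|_2^2-\|A(y-x+\sigma g)\|_2^2\big).
$$
So Lemma~\ref{smoothing} gives
$$
\Phi(y)\ge\exp\Big(-c^2n-\frac{9c_1^2}{2a^2}n-\frac{c'n}4\Big)\ge e^{-c'n/2},
$$
once $c$ and $c_1$ are small enough. By \eqref{Phi} and Markov's inequality, such a $y\in\NN$ exists with probability at most $2|\NN|e^{-c'n/2}$. Finally choose $c_0$ so small that $|\NN|\le e^{c'n/4}$.
\end{proof}

From now on, $c_0$ and $c_1$ are the constants that this proposition provides for the matrix under discussion.

\section{Small ball probabilities for $Ay$, on average}\label{s:average}

In this section $\nu\in(0,1/20]$ and $\kappa,\alpha\in(0,1)$ are parameters. The constants $C,c$ may depend on $\nu$ and $\kappa$. \emph{They do not depend on $\alpha$.}

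\subsection{Measuring structure on a block}

Call an index $i$ \emph{heavy} if $\sum_j\E a_{ij}^2>10Kn$. There are at most $n/10$ heavy indices. Fix sets $I_0\subseteq I\subseteq[n]$ such that $|I_0|=\lceil\nu n\rceil$, $|I|\le n/3$, and $I$ contains all heavy indices. Put $R=(80K/p\nu)^{1/2}$.

If $i\notin I$, at most $\nu n/2$ indices $j$ have $\E a_{ij}^2>20K/\nu$. So by \eqref{r},
\begin{equation}\label{many}
\P\{r_{ij}\le R\}\ge1/2\quad\text{for at least $\nu n/2$ indices } j\in I_0 .
\end{equation}
For $i\notin I$ and $y\in\R^I$ define
$$
\Psi_i(y)=p\sum_{j\in I_0}\E\big[\sin^2(y_jr_{ij}/2)\one_{\{r_{ij}\le R\}}\big].
$$
This function is even. By \eqref{psi}, and by $|\sin(a+b)|\le|\sin a|+|\sin b|$ with Minkowski's inequality,
\begin{equation}\label{Psi}
0\le\E e^{i\ip y{\zeta_i}}\le e^{-\Psi_i(y)},\qquad
\big|\sqrt{\Psi_i(y)}-\sqrt{\Psi_i(y')}\big|\le R\|y-y'\|_2 .
\end{equation}

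\begin{definition}
A vector $y\in\R^I$ is \emph{unstructured up to $T$} if
$$\Psi_i(\theta y)\ge\min(\kappa\theta^2n,\ \alpha n/4)\qquad\text{for all }i\notin I,\ |\theta|\le T .$$
\end{definition}

\begin{proposition}[Averaged small ball probability]\label{average}
There is $\beta\in(0,1)$, which depends on $\alpha$, with the following property. Let $e^{-\beta n}\le\e\le1$ and $\tau=\e\sqrt n$. Let $y\in\R^I$ be unstructured up to $1/\tau$. Then for every $u\in\R^n$,
$$
\int_{\{y'\in\R^{I^c}:\ \|y'\|_2\le3\sqrt n\}}\E\exp\Big(-\frac{\|A(y,y')-u\|_2^2}{2\tau^2}\Big)\,dy'\le(C\e)^n .
$$
\end{proposition}

The exponent is $n$ rather than $n-|I|$. The rows indexed by $I$ make their contribution through the integration in $y'$.

\subsection{One row}

We use the kernel
$$
\omega(t)=\frac32\int_{-1}^1(1-|\theta|)^2e^{i\theta t}\,d\theta=\frac{6(t-\sin t)}{t^3},
$$
which satisfies $ce^{-t^2/2}\le\omega(t)\le1$. The next lemma is a version of the conditioned Littlewood--Offord theorem of \cite{CJMS1}.

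\begin{lemma}[Joint estimate]\label{row}
In the setting of Proposition~\ref{average}, with $\beta$ small enough, let $i\notin I$ and $\omega_i=\omega(\ip{\zeta_i}y/\tau)$. Then $\E\omega_i\le C\e$. Moreover, every subspace $E\subseteq\R^I$ of dimension $m\ge1$ satisfies
$$
\E\big[\omega_i\one_{\{\|P_E\zeta_i\|_2^2\le c_3m\}}\big]\le C\e\,e^{-c_3m/2},
$$
where $c_3\in(0,1)$ does not depend on $\alpha$.
\end{lemma}

\begin{proof}
Write $\zeta=\zeta_i$, $\Psi=\Psi_i$ and $\Pi(x)=\E e^{i\ip x\zeta}\ge0$. Let $\theta$ be a random variable with density $\frac32\tau(1-\tau|\theta|)_+^2$, so that $\omega_i=\E_\theta e^{i\theta\ip y\zeta}$. If $\beta\le\alpha/32$, then
\begin{equation}\label{theta}
\E_\theta e^{-\Psi(\theta y)/8}\le\frac{3\tau}2\int_\R e^{-\kappa\theta^2n/8}\,d\theta+e^{-\alpha n/32}\le C\e .
\end{equation}
By \eqref{Psi}, this gives $\E\omega_i=\E_\theta\Pi(\theta y)\le C\e$.

By Markov's inequality, the second claim will follow from
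\begin{equation}\label{joint}
\E\big[\omega_ie^{-\|P_E\zeta\|_2^2/2}\big]\le C\e\,e^{-c_3m}.
\end{equation}
If $m\ge(2/c_2)\log(1/\e)$, this is a consequence of $\omega_i\le1$ and Lemma~\ref{lazy}(ii). Otherwise $m\le2\beta n/c_2$, and a small enough $\beta$ ensures $16R^2m\le\alpha n/4$. Let $g$ be standard Gaussian in $E$. The left side of \eqref{joint} equals $\E_{\theta,g}\Pi(\theta y+g)$. We cover the range of $(\theta,g)$ by three regions.

\emph{Large $g$: $\|g\|_2^2>4m$.} This has probability at most $e^{-cm}$. For fixed $g$,
$$\E_\theta\Pi(\theta y+g)=\E\big[\omega_ie^{i\ip g\zeta}\big]\le\E\omega_i\le C\e .$$

\emph{Small $\theta$: $\kappa\theta^2n<16R^2m$.} This has probability at most $C\e\sqrt m$. For fixed $\theta$, Lemma~\ref{lazy}(ii) gives
$$\E_g\Pi(\theta y+g)=\E\big[e^{i\theta\ip y\zeta}e^{-\|P_E\zeta\|_2^2/2}\big]\le Ce^{-c_2m}.$$

\emph{The remaining region.} Here $\Psi(\theta y)\ge16R^2m\ge4R^2\|g\|_2^2$. So \eqref{Psi} gives
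$$\Psi(\theta y+g)\ge\Psi(\theta y)/4\ge\Psi(\theta y)/8+2m .$$
By \eqref{theta}, the contribution is at most $C\e e^{-2m}$.

The three bounds add up to \eqref{joint}.
\end{proof}

\subsection{Proof of Proposition~\ref{average}}

On a ball of radius $3\sqrt n$ centered at the origin, in dimension at most $n$, Lebesgue measure is at most $C^n$ times the standard Gaussian measure. Apply Lemma~\ref{comparison} and integrate in $y'$ against the Gaussian measure. This bounds our integral by
\begin{equation}\label{target}
C^n\,\E\Big[\det(\Id+\tau^{-2}GG^*)^{-1/2}\prod_{i\notin I}\omega_i\Big].
\end{equation}

Put $d=|I|$ and go through the rows of $G$ in order. At each step let $E\subseteq\R^I$ be the orthogonal complement of the rows accepted so far. Accept the current row $\zeta_i$ if $\|P_E\zeta_i\|_2^2>c_3\dim E$. Let $S$ be the final set of accepted indices, and $m=d-|S|$.

The determinant in \eqref{target} is the sum of all principal minors of $\tau^{-2}GG^*$, and these are non-negative. The minor indexed by $S$ is a Gram determinant, and is at least $\prod_{j=m+1}^d c_3j/(\e^2n)$. Since $\prod_{j\le d}n/j\le e^n$, we obtain
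$$
\det(\Id+\tau^{-2}GG^*)^{-1/2}\le C^n\e^{d-m}.
$$

Now fix a possible value $S_0$ of $S$. At least $n-2d\ge n/3$ rows are rejected, each at a step with $\dim E\ge m$. Integrate out the rows from the last to the first. Use the second bound of Lemma~\ref{row} for rejected rows if $m\ge1$, and the first bound in all other cases. This gives
$$
\E\Big[\one_{\{S=S_0\}}\prod_{i\notin I}\omega_i\Big]\le(C\e)^{n-d}e^{-c_3mn/6}\le(C\e)^{n-d}\e^m,
$$
provided $\beta\le c_3/6$. Multiply the last two bounds and sum over the at most $2^n$ sets $S_0$. \qed

\section{Estimating additive structure}

Fix $\gamma\in(0,1)$ and $M\ge1$. For $J\subseteq[n]$ and numbers $d_j\in[1/2,M]$, put
$$
S_J(x)=\sum_{j\in J}\sin^2(d_jx_j).
$$

\begin{theorem}[Structure theorem]\label{structure}
Let $A$ satisfy \condA, let $|J|\ge\gamma n$, and let $u\in\R^n$. With probability at least $1-Ce^{-cn}$, every solution of $Ax=u$ with $1\le\|x\|_2\le e^{cn}$ satisfies
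$$S_J(x)\ge c\min(\|x\|_2^2,\,n).$$
Here $C,c>0$ depend only on $p,K,\gamma,M$.
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to one scale.}
We will find $\alpha,\beta>0$ such that for every $u\in\R^n$ and every $\theta_*\in[1,e^{\beta n/2}]$,
\begin{equation}\label{core}
\P\big\{\exists x:\ Ax=u,\ \sqrt n\le\|x\|_2\le2\sqrt n,\ S_J(\theta_*x)\le\alpha n\big\}\le Ce^{-cn}.
\end{equation}
This suffices. Indeed, let $2^k\sqrt n\le\|x\|_2\le2^{k+1}\sqrt n$, and apply \eqref{core} to $2^{-k}u$ with $\theta_*=\max(2^k,1)$. Outside the exceptional event, we get $S_J(x)>\alpha n$ if $k\ge0$. If $k<0$, the inequality $|\sin2t|\le2|\sin t|$ gives $S_J(x)\ge4^kS_J(2^{-k}x)\ge\alpha\|x\|_2^2/4$. Only $O(n)$ values of $k$ are needed.

\emph{Step 2: the blocks and the least common denominator.}
Let $\nu=\min(\gamma,c_0c_1^2/2,1/20)$ and fix $J_0\subseteq J$ with $|J_0|=\lceil\nu n\rceil$. Apply Proposition~\ref{comp} to $u/\sqrt n$, and then Lemma~\ref{spread}. Outside an event of probability $Ce^{-cn}$, every $x$ in \eqref{core} satisfies
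$$
c_1/\sqrt2\le|x_j|\le2/\sqrt{c_0}\qquad(j\in I_0)
$$
for some set $I_0$ of size $\lceil\nu n\rceil$. Fix $I_0$, at the price of a factor $2^n$. Let $I$ consist of $I_0$, $J_0$ and the heavy indices. Then $|I|\le n/3$, and we are in the setting of Section~\ref{s:average}.

Put $\theta_0=\sqrt{c_0}/(2R)\le1$ and $\kappa=p\nu c_1^2/256$. By \eqref{many} and $\sin^2t\ge t^2/2$ for $|t|\le1/2$,
\begin{equation}\label{smalltheta}
\Psi_i(\theta x_I)\ge4\kappa\theta^2n\qquad(i\notin I,\ |\theta|\le\theta_0).
\end{equation}
Let $\alpha$ be a small constant, to be chosen last, and let $\beta$ be given by Proposition~\ref{average}. The constants below do not depend on $\alpha$, although the lower bound on $n$ does. Define
$$
D(x)=\inf\Big\{\theta\ge\theta_0:\ \min_{i\notin I}\Psi_i(\theta x_I)\le\alpha n\Big\}.
$$
There is a number $D=2^k\theta_0$, $k\ge0$, with $D\le\min(D(x),\theta_*)<2D$. Fix $D$, at the price of a factor $O(n)$. Put
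$$
\e=n^{-1/4}/D\in[e^{-\beta n},1],\qquad\tau=\e\sqrt n .
$$

\emph{Step 3: the neighborhood of $x$.}
Choose $C_1$ with $\P\{\|g\|_2>C_1\sqrt n\}\le e^{-Kn}/2$, and let $\|y-x\|_2\le C_1\e\sqrt n$. Then $\|y\|_2\le3\sqrt n$. For $|\theta|\le2D$, replacing $x$ by $y$ changes $\sqrt{\Psi_i(\theta x_I)}$ and $\sqrt{S_{J_0}(\theta x)}$ by at most $C|\theta|\e\sqrt n\le2Cn^{1/4}$. We draw two conclusions.

\begin{enumerate}[(a)]
\item The vector $y_I$ is unstructured up to $1/\tau$. For $|\theta|\le\theta_0$ this follows from \eqref{smalltheta}, since $\e\to0$. For $\theta_0\le|\theta|\le1/\tau$ it follows from $1/\tau<D\le D(x)$.
\item Either $S_{J_0}(\theta_*y)\le4\alpha n$, or $\Psi_i(\theta y_I)\le4\alpha n$ for some $i\notin I$ and some $\theta\in(\theta_0+n^{-1}\mathbb Z)\cap[\theta_0,2D]$. The first case occurs if $\theta_*\le D(x)$. Otherwise take for $\theta$ the value $D(x)$ rounded down to this grid, and use \eqref{Psi}.
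\end{enumerate}
Both conditions involve only $y_I$. Let $\Omega\subseteq\R^I$ be the deterministic set of vectors of norm at most $3\sqrt n$ that satisfy (a) and (b).

\emph{Step 4: the volume of $\Omega$.}
Let $g_1$ be standard normal and $|a|\ge\theta_0/2$. Then $ag_1$ modulo $\pi$ has a bounded density, so $\E\exp(-t\sin^2(ag_1))\le Ct^{-1/2}$ for $t>0$. For small $\alpha$, Markov's inequality gives
$$
\P\{S_{J_0}(\theta_*g)\le4\alpha n\}\le e^{4n}\,\E e^{-S_{J_0}(\theta_*g)/\alpha}\le e^{4n}(C\sqrt\alpha)^{\nu n}.
$$
For an index $j$ as in \eqref{many}, the $j$-th term of $\Psi_i(\theta g)$ is at least
$\frac p2\E[\sin^2(\theta g_jr_{ij}/2)\mid r_{ij}\le R]$, where the expectation is over $r_{ij}$. So Jensen's inequality and the same argument give
$$
\P\{\Psi_i(\theta g)\le4\alpha n\}\le e^{4n}(C\sqrt\alpha)^{\nu n/2}\qquad(\theta\ge\theta_0).
$$
There are at most $C^n$ pairs $(i,\theta)$ in (b). Comparing Lebesgue and Gaussian measure as before, we obtain $\vol(\Omega)\le C^n\alpha^{\nu n/4}$.

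\emph{Step 5: conclusion.}
By Lemma~\ref{det}, the event $\DD=\{\det(\Id+A^2/n)^{1/2}\le e^{Kn}\}$ fails with probability at most $e^{-n/2}$. It does not depend on $I_0$ or $D$, so we discard its complement only once. Put
$$
F(y)=\exp\Big(-\frac{\|Ay-u\|_2^2}{2\tau^2}\Big),\qquad
\Phi=\int_{\{y_I\in\Omega,\ \|y_{I^c}\|_2\le3\sqrt n\}}F(y)\,dy .
$$
Proposition~\ref{average} gives $\E\Phi\le(C\e)^n\vol(\Omega)$.

Suppose that $\DD$ holds and that a vector $x$ as above exists. By Lemma~\ref{smoothing}, $\E_gF(x+\e g)\ge e^{-Kn}$. At least half of this expectation comes from $\|g\|_2\le C_1\sqrt n$. The density of $x+\e g$ is at most $(2\pi\e^2)^{-n/2}$, so Step~3 gives $\Phi\ge\frac12e^{-Kn}(2\pi\e^2)^{n/2}$.

By Markov's inequality, this has probability at most $C^n\alpha^{\nu n/4}$. The union over $I_0$ and $D$ only changes $C$. We now choose $\alpha$ so that the bound is at most $e^{-n}$. This proves \eqref{core}.
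\end{proof}

\section{Small ball probabilities for quadratic forms}\label{s:quadratic}

In this section $B$ is an $(n-1)\times(n-1)$ matrix satisfying \condA. The vector $X\in\R^{n-1}$ is independent of $B$, has independent coordinates, and satisfies
\begin{equation}\label{X}
\LL(X_j,1)\le1-p,\qquad\E\|X\|_2^2\le Kn .
\end{equation}

\subsection{Weights}

For $V\in\R^{n-1}$ put $y=y(V)=\|V\|_2^2/n$. Let $\mu_V$ be the empirical distribution of the $2(n-1)$ numbers $\pm V_j$. A \emph{standard weight} is a function
$$
W(V)=y\,e^{-ay}\prod_{l=1}^r\int\cos(\theta_lx)\,d\mu_V(x),
$$
where $a\ge1$, $r\ge0$ and $\theta_l\in\R$ do not depend on $n$. The simplest one is
$$w(V)=ye^{-y},$$
and it is the only one needed for Theorem~\ref{main}. Every standard weight satisfies $|W|\le w\le1$.

Let $h=\sqrt{2a/n}\,g+\sum_l\pm\theta_le_{j_l}$, where the signs and the indices $j_l$ are independent and uniform. Then
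\begin{equation}\label{h}
W(V)=y\,\E_he^{i\ip hV},\qquad\E\|Qh\|_2^2\le C_W\|Q\|_\HS^2/n\quad\text{for every matrix }Q .
\end{equation}
Constants $C_W$ may depend on $W$ in addition to $p$ and $K$.

For $\ell>0$ define
$$
\Gamma(\ell,s)=\begin{cases}\min(1,1/\ell),&|s|\le\max(1,\ell),\\
\ell^{1/2}|s|^{-3/2}+s^{-2},&|s|>\max(1,\ell).\end{cases}
$$
Direct integration gives
\begin{equation}\label{Gamma}
\int_\R\Gamma(\ell,s)\,ds\le8,\qquad
\int_{|s|>T}\Gamma(\ell,s)\,ds\le6T^{-1/4}\quad\text{if }T\ge1,\ \ell\le\sqrt T .
\end{equation}
It is essential that the first bound does not depend on $\ell$.

\begin{theorem}[Weighted characteristic function]\label{quadratic}
There is $b>0$, depending only on $p$ and $K$, such that the following holds with $\Lambda=e^{bn}$. Let $\GG$ be the event that $Q=B^{-1}$ exists and $\|Q\|\le\Lambda$. For a standard weight $W$, put
$$
\varphi(s)=\E_X\big[W(QX)\,e^{is\ip{QX}X/\sqrt n}\big],\qquad\ell=\|Q\|_\HS/\sqrt n .
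$$
Then for $n\ge n_0(p,K,W)$ and $|s|\le\Lambda$,
$$
\E_B\Big[\one_\GG\big(|\varphi(s)|-C_W\Gamma(\ell,s)\big)_+\Big]\le\Lambda^{-2}.
$$
\end{theorem}

We work on $\GG$ throughout the proof, and write $q=\|Q\|_\HS$. Call a non-negative function $\mathcal R$ of $B$ \emph{negligible} if $\E\one_\GG\mathcal R\le\Lambda^Ce^{-cn}$ for large $n$, where $C,c$ depend only on $p,K$ and not on $b$. We denote such functions by $\mathrm{negl}$. They remain negligible under addition, multiplication by $\Lambda^C$, and taking square roots. They also remain negligible under averaging over parameters independent of $B$, as all our bounds will be uniform in these parameters.

\subsection{Random signs}

Put $\gamma=p/32$ and $M=\sqrt{2K/p}$. Fix numbers $d_j\in[1/2,M]$, and let $\sigma_j$ be independent uniform signs. For a set $J$ write $U_J=\sum_{j\in J}d_j\sigma_je_j$. For all vectors $x$ and $v$,
\begin{equation}\label{signs}
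|\E e^{i\ip x{U_J}}|\le e^{-S_J(x)/2},\qquad
\big|\E\ip v{U_J}^2e^{i\ip x{U_J}}\big|\le C\|v\|_2^2\,e^{-S_J(x)/4}.
\end{equation}
The first bound follows from $|\cos t|\le e^{-(\sin^2t)/2}$. For the second, expand the square and use, for $j\ne k$,
$$
\E\,\sigma_j\sigma_ke^{i\ip x{U_J}}=-\sin(d_jx_j)\sin(d_kx_k)\prod_{l\in J\setminus\{j,k\}}\cos(d_lx_l).
$$
With the Cauchy--Schwarz inequality this gives the bound $M^2\|v\|_2^2(1+eS_J(x))e^{-S_J(x)/2}$, which suffices.

Let $|J|\ge\gamma n$. For small $b$, Theorem~\ref{structure} applied to $B$ shows that
\begin{equation}\label{use}
e^{-S_J(Qu)/4}\le Ce^{-c\|Qu\|_2^2}+\mathrm{negl}\qquad\text{for every fixed $u$ with }\|u\|_2\le\Lambda^5 .
\end{equation}
(When $\|Qu\|_2<1$ this is trivial.) Consequently, for every fixed vector $m$ and $0<t\le\Lambda^2$,
\begin{align}
\E_\sigma e^{-t^2\|Q(m+U_J)\|_2^2/2}
&=\E_g\E_\sigma e^{it\ip{Qg}{m+U_J}}\le\E_ge^{-S_J(tQg)/2}\notag\\
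&\le C\det(\Id+ct^2Q^2)^{-1/2}+\mathrm{negl}\notag\\
&\le C\min\big(1,1/(tq)\big)+\mathrm{negl}.\label{ball}
\end{align}
Here we discarded the event $\|g\|_2>n$, and used $\det(\Id+ct^2Q^2)\ge1+ct^2q^2$.

\begin{lemma}[Decoupling]\label{decoupling}
Let $X=m+U_T$, where $m$ and $T$ are fixed, $\|m\|_2\le\Lambda^3$ and $|T|\ge4\gamma n$. Let $n^{-1/2}\le|t|\le\Lambda$. Put $f(X)=\ip{QX}X$ and $\mu=\min(1,1/(|t|q))$. Then
\begin{align*}
\big|\E_Xe^{itf(X)}\big|^2&\le C\mu+\mathrm{negl},\\
\big\|\E_X\,QX\,e^{itf(X)}\big\|_2^2&\le Ct^{-2}\mu+\mathrm{negl},\\
\big|\E_X\|QX\|_2^2\,e^{itf(X)}\big|^2&\le C(q^2t^{-2}+t^{-4})\mu+\mathrm{negl}.
\end{align*}
\end{lemma}

\begin{proof}
Let $X'$ be an independent copy of $X$. Put $Y=(X-X')/2$ and $Z=(X+X')/2$, so that $f(X)-f(X')=4\ip{QZ}Y$. The three left sides are the expectations of $e^{4it\ip{QZ}Y}$ multiplied, respectively, by
\begin{gather*}
1,\qquad\ip{QX}{QX'}=\|QZ\|_2^2-\|QY\|_2^2,\\
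\|QX\|_2^2\|QX'\|_2^2=\|QZ\|_2^4+\|QY\|_2^4+2\|QZ\|_2^2\|QY\|_2^2-4\ip{Q^2Z}Y^2 .
\end{gather*}
Condition on the set $J\subseteq T$ where $X$ and $X'$ differ. Then $Y$ and $Z$ are independent, and are distributed as $U_J$ and $m+U_{T\setminus J}$. Up to a negligible error, we may assume that $|J|\ge\gamma n$ and $|T\setminus J|\ge\gamma n$. By \eqref{use} and \eqref{ball}, for $0\le k\le4$,
\begin{align}
\E_Z\|QZ\|_2^k\,e^{-S_J(4tQZ)/4}
&\le C|t|^{-k}\,\E_Ze^{-ct^2\|QZ\|_2^2}+\mathrm{negl}\notag\\
&\le C|t|^{-k}\mu+\mathrm{negl}.\label{moments}
\end{align}
The same holds with $Z,J$ replaced by $Y,T\setminus J$.

For the terms $\|QZ\|_2^k$, $k=0,2,4$, average over $Y$ by the first bound in \eqref{signs} and apply \eqref{moments}. For the terms $\|QY\|_2^k$, average over $Z$ instead. In the two mixed terms, average over $Y$ by the second bound in \eqref{signs}, using
$$
\|QY\|_2^2=\sum_j\ip{Qe_j}Y^2,\qquad\|Q^2Z\|_2\le q\|QZ\|_2 .
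$$
Each mixed term is then at most $Cq^2$ times the left side of \eqref{moments} with $k=2$.
\end{proof}

\subsection{Proof of Theorem~\ref{quadratic}}

\emph{Step 1: extracting signs.}
Generate $X$ by taking two independent copies $X^{(1)},X^{(2)}$ and choosing each coordinate from one of them by a fair coin. Let
$$T=\{j:\ 1\le|X_j^{(1)}-X_j^{(2)}|\le2M\}.$$
By \eqref{X}, at least $n/2-1$ indices have $\E X_j^2\le2K$. Each of them belongs to $T$ with probability at least $p-K/M^2=p/2$, independently of the others. So $|T|\ge pn/8=4\gamma n$ with probability at least $1-e^{-cn}$.

Condition on both copies and on the coins outside $T$. Then $X$ has the law of $m+U_T$, with $d_j=|X_j^{(1)}-X_j^{(2)}|/2$ for $j\in T$. By Markov's inequality, $\|m\|_2\le\Lambda^2$ with probability at least $1-Cn\Lambda^{-4}$. Since $|W|\le1$, the exceptional cases contribute at most $\Lambda^{-3}$ to $|\varphi(s)|$ when $b$ is small. In Steps 2 and 3, $\varphi$ denotes the conditional expectation in a non-exceptional case.

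\emph{Step 2: small frequencies.}
Since $|W(V)|\le Ce^{-\|V\|_2^2/2n}$, inequality \eqref{ball} with $t=n^{-1/2}$ gives
$$|\varphi(s)|\le C\min(1,1/\ell)+\mathrm{negl}.$$

\emph{Step 3: large frequencies.}
Let $|s|>\max(1,\ell)$ and $t=s/\sqrt n$. Use the representation \eqref{h}. The event $\|h\|_2>n$ has a negligible contribution. For any other $h$, put $a_h=h/(2t)$ and $\widetilde X=X+a_h$. Then
\begin{gather*}
tf(X)+\ip h{QX}=tf(\widetilde X)-tf(a_h),\\
\|QX\|_2^2=\|Q\widetilde X\|_2^2-2\ip{Q\widetilde X}{Qa_h}+\|Qa_h\|_2^2 .
\end{gather*}
Lemma~\ref{decoupling} applies to $\widetilde X$, because $\|m+a_h\|_2\le\Lambda^3$. With \eqref{h} it gives
\begin{align*}
|\varphi(s)|&\le\frac{C\sqrt\mu}n\,\E_h\Big[\frac q{|t|}+\frac1{t^2}+\frac{\|Qa_h\|_2}{|t|}+\|Qa_h\|_2^2\Big]+\mathrm{negl}\\
&\le C_W\sqrt\mu\,\Big[\frac\ell{|s|}+\frac1{s^2}+\frac{\ell^2}{s^2}\Big]+\mathrm{negl}.
\end{align*}
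Here $\mu=\min(1,1/(|s|\ell))$ and $\ell\le|s|$. So the first term is at most $C_W(\ell^{1/2}|s|^{-3/2}+s^{-2})$.

Finally, average over the conditioning, and choose $b$ so small that the negligible terms have expectation at most $\Lambda^{-3}$. \qed

\section{Consequences: counting eigenvalues}\label{s:counting}

We prove the following estimates of Wegner and Minami type \cite{Wegner,Minami}.

\begin{theorem}[Eigenvalue counts]\label{wegner}
Let $A$ satisfy \condA, and let $\Delta\subseteq[-K\sqrt n,K\sqrt n]$ be an interval. Then
$$\E N_A(\Delta)\le C\sqrt n\,|\Delta|+Ce^{-cn}.$$
If $|\Delta|\le n^{-1/2}$, then also
$$\E\big[N_A(\Delta)\one_{\{N_A(\Delta)\ge2\}}\big]\le Cn|\Delta|^2+Ce^{-cn}.$$
\end{theorem}

Theorem~\ref{main} follows from the first bound, with $2K$ in place of $K$ and $\Delta=[z-\e n^{-1/2},z+\e n^{-1/2}]$. Here we may assume $\e\le1$.

\subsection{Spectral averaging}

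Let $\rho(t)$ be the probability density proportional to $(\sin(t/4)/t)^4$. It is bounded and has finite variance. Its Fourier transform $\widehat\rho$ is supported in $[-1,1]$, and $|\widehat\rho|\le1$. For $\delta\in(0,1]$ put $\rho_\delta(t)=\delta^{-1}\rho(t/\delta)$ and
$$\widetilde A=A+\delta\diag(\xi_1,\dots,\xi_n),$$
where the $\xi_k$ are iid with density $\rho$ and independent of $A$. By Chebyshev's inequality,
\begin{equation}\label{close}
\P\{\|\widetilde A-A\|>\delta^{1/2}\}\le Cn\delta .
\end{equation}

The matrix $\widetilde A$ satisfies \condA{} with parameters that do not depend on $\delta$. Let $c_0,c_1$ be its constants from Proposition~\ref{comp}. Call $k$ \emph{good} if $\sum_j\E a_{kj}^2\le4Kn/(c_0c_1^2)$. At most $c_0c_1^2n/4$ indices are not good.

Let $B_k$ be $\widetilde A$ with row and column $k$ removed, and let $X\in\R^{n-1}$ be column $k$ without its diagonal entry. For good $k$ and $|z|\le1$, the pair $(B_k-z,X)$ meets the assumptions of Section~\ref{s:quadratic}, with parameters that depend only on $p$ and $K$. Take $\Lambda=e^{bn}$ from Theorem~\ref{quadratic} for these parameters, and fix
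$$\delta=\Lambda^{-1/4}.$$
Write
$$
Q_z=(B_k-z)^{-1},\qquad F_k(z)=z+\ip{Q_zX}X .
$$
For a vector $v$ with $v_k\ne0$, put $V^{(k)}(v)=-(v_j/v_k)_{j\ne k}$. Below, $\sum_{\lambda\in\Delta}$ runs over the eigenvalues of $\widetilde A$ in $\Delta$, and $v$ is the corresponding unit eigenvector. Terms with $v_k=0$ are understood to be zero.

\begin{lemma}[Spectral averaging]\label{averaging}
Let $W$ be a bounded measurable function, and let $\EE$ be an event determined by $B_k$. Then
$$
\E\Big[\one_\EE\sum_{\lambda\in\Delta}v_k^2\,W(V^{(k)}(v))\Big]
=\int_\Delta\E\big[\one_\EE\,\rho_\delta(F_k(z)-a_{kk})\,W(Q_zX)\big]\,dz .
$$
\end{lemma}

\begin{proof}
Condition on everything except $\xi_k$. Then $\widetilde a_{kk}$ has density $\rho_\delta(\cdot-a_{kk})$.

Suppose that $\widetilde A$ has an eigenvector with $v_k\ne0$ whose eigenvalue $z$ is in the spectrum of $B_k$. Then $(B_k-z)V=X$ for some $V$, and $\widetilde a_{kk}=z+\ip XV$. The right side does not depend on the choice of the solution $V$. So this happens for only finitely many values of $\widetilde a_{kk}$, and has probability zero.

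A point $z$ outside the spectrum of $B_k$ is an eigenvalue of $\widetilde A$ if and only if $F_k(z)=\widetilde a_{kk}$. In that case it is simple, $V^{(k)}(v)=Q_zX$, and
$$v_k^2=\frac1{1+\|Q_zX\|_2^2}=\frac1{F_k'(z)} .$$
The identity is now the change of variables $\widetilde a_{kk}=F_k(z)$ on each interval where $F_k$ is continuous.
\end{proof}

Taking $W=1$ and summing over $k$ gives the crude bound $\E N_{\widetilde A}(\Delta)\le Cn|\Delta|/\delta$. The same argument applies to $B_k$. Hence the event $\GG_z=\{\|Q_z\|\le\Lambda\}$ satisfies $\P(\GG_z^c)\le Cn/(\delta\Lambda)$, and so
\begin{equation}\label{offG}
\sqrt n\,\|\rho_\delta\|_\infty\,\P(\GG_z^c)\le Cn^{3/2}\Lambda^{-1/2}\le\delta .
\end{equation}
By Fourier inversion,
\begin{equation}\label{inversion}
\sqrt n\,\rho_\delta(x)=\frac1{2\pi}\int_{|s|\le\sqrt n/\delta}\widehat\rho(\delta s/\sqrt n)\,e^{isx/\sqrt n}\,ds,
\end{equation}
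and $\sqrt n/\delta\le\Lambda$. Substitute $x=F_k(z)-a_{kk}$, multiply by $w(Q_zX)$, and average over $X$, which is independent of $B_k$ and $a_{kk}$. On $\GG_z$ we apply Theorem~\ref{quadratic} and \eqref{Gamma}, and on its complement we apply \eqref{offG}. For good $k$ and $|z|\le1$, this gives
$$
\sqrt n\,\E\big[\one_\EE\,\rho_\delta(F_k(z)-a_{kk})\,w(Q_zX)\big]\le C\big(\P(\EE)+\delta\big).
$$
By Lemma~\ref{averaging}, for good $k$ and $\Delta\subseteq[-1,1]$,
\begin{equation}\label{key}
\E\Big[\one_\EE\sum_{\lambda\in\Delta}v_k^2\,w(V^{(k)}(v))\Big]\le\frac{C|\Delta|}{\sqrt n}\big(\P(\EE)+\delta\big).
\end{equation}

\subsection{Proof of Theorem~\ref{wegner}}

By subdividing $\Delta$ and shifting $A$, we may assume that $\Delta\subseteq[-n^{-1/2},n^{-1/2}]$. Let $\Delta^+$ be the $\delta^{1/2}$-neighborhood of $\Delta$. By \eqref{close} and Weyl's inequality, $N_A(\Delta)\le N_{\widetilde A}(\Delta^+)$ outside an event of probability $Cn\delta$. All counts are at most $n$. So it is enough to prove both bounds for $\widetilde A$ and $\Delta^+$.

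Let $\UU$ be the event that all unit eigenvectors of $\widetilde A$ with eigenvalues in $[-1,1]$ are incompressible. Proposition~\ref{comp} with $u=0$ gives $\P(\UU^c)\le Ce^{-cn}$.

By Lemma~\ref{spread}, an incompressible $v$ has at least $c_0c_1^2n/4$ good indices $k$ with $c_1^2/2\le nv_k^2\le1/c_0$. For these indices, $y(V^{(k)}(v))=(v_k^{-2}-1)/n$ lies between two positive constants. Therefore, on $\UU$,
\begin{equation}\label{count}
N_{\widetilde A}(\Delta^+)\le C\sum_{k\text{ good}}\ \sum_{\lambda\in\Delta^+}v_k^2\,w(V^{(k)}(v)).
\end{equation}
Taking expectations and using \eqref{key} with the sure event proves the first bound.

For the second bound we use interlacing, in the spirit of \cite{CGK}. If $N_{\widetilde A}(\Delta^+)\ge2$, then for every $k$ the event $\EE_k=\{N_{B_k}(\Delta^+)\ge1\}$ holds. The first bound, applied to $B_k$, gives $\P(\EE_k)\le C\sqrt n|\Delta^+|+Ce^{-cn}$. Insert $\one_{\EE_k}$ into the $k$-th term of \eqref{count} and use \eqref{key} again. \qed

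\section{The sharp constant}

\subsection{The density of states below the eigenvalue spacing}

\begin{theorem}[Flatness]\label{flat}
Let $A$ satisfy \condA, and assume that $\sum_j\E a_{kj}^2\le Kn$ for every $k$. There is $c>0$, depending only on $p$ and $K$, with the following property. For every $\kappa>0$ there are $\tau>0$ and $n_0$, depending only on $p,K,\kappa$, such that
$$
\left|\frac{\E N_A(\Delta)}{\sqrt n\,|\Delta|}-\frac{\E N_A(\Delta')}{\sqrt n\,|\Delta'|}\right|\le\kappa
$$
for all $n\ge n_0$ and all intervals $\Delta,\Delta'\subseteq[-\tau n^{-1/2},\tau n^{-1/2}]$ of length at least $e^{-cn}$.
\end{theorem}

We keep the notation of Section~\ref{s:counting}. Now every index is good. For a weight $W$ define
$$
f_{k,W}(z)=\sqrt n\,\E\big[\rho_\delta(F_k(z)-a_{kk})\,W(Q_zX)\big].
$$

\begin{lemma}[Equicontinuity]\label{equi}
For every standard weight $W$ and every $\kappa>0$ there is $\tau>0$ such that, for large $n$, all $k$ and all $|z|\le\tau n^{-1/2}$,
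$$|f_{k,W}(z)-f_{k,W}(0)|\le\kappa .$$
\end{lemma}

\begin{proof}
Let $\ell_z=\|Q_z\|_\HS/\sqrt n$. We first show that for fixed $L\ge1$, uniformly in $|z|\le1$,
\begin{equation}\label{tight}
\P\{\ell_z>L\}\le C/L+o(1).
\end{equation}
By Theorem~\ref{wegner}, $B_k$ has an eigenvalue within $1/(L\sqrt n)$ of $z$ with probability at most $C/L+o(1)$. Split the other eigenvalues $\lambda$ dyadically according to $|\lambda-z|$. Those farther than $\sqrt n$ contribute at most $1$ to $\sum(\lambda-z)^{-2}$. By Theorem~\ref{wegner}, the rest contribute at most $CLn$ in expectation. Markov's inequality gives \eqref{tight}.

Fix $T\ge1$. By \eqref{inversion}, \eqref{offG}, Theorem~\ref{quadratic}, \eqref{Gamma}, and \eqref{tight} with $L=\sqrt T$,
\begin{equation}\label{truncated}
f_{k,W}(z)=\frac1{2\pi}\int_{-T}^T\widehat\rho(\delta s/\sqrt n)\,\E\,\Xi(z,s)\,ds+O(C_WT^{-1/4})+o(1),
\end{equation}
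where $\Xi(z,s)=W(Q_zX)\exp\big(is(F_k(z)-a_{kk})/\sqrt n\big)$.

Suppose that $\|Q_0\|\le L\sqrt n$ and $|z|\le\tau n^{-1/2}$, where $\tau L\le1/4$. Put $V_z=Q_zX$ and $y_0=y(V_0)$. Then $\|Q_z\|\le2L\sqrt n$, and the resolvent identity gives
$$
\|V_z-V_0\|_2\le2\tau L\|V_0\|_2,\qquad
\frac{|F_k(z)-F_k(0)|}{\sqrt n}=\frac{|z|\,|1+\ip{V_z}{V_0}|}{\sqrt n}\le\tau(1+2y_0).
$$
Direct differentiation shows that $\|\nabla W(V)\|_2\le C_Wn^{-1/2}(1+y)^{3/2}e^{-y}$. On the segment from $V_0$ to $V_z$ we have $y_0/4\le y\le9y_0/4$. Hence $|W(V_z)-W(V_0)|\le C_W\tau L$. Since $|W(V_0)|\le y_0e^{-y_0}$, it follows that
$$|\Xi(z,s)-\Xi(0,s)|\le C_W\tau(L+T)\qquad(|s|\le T).$$
We always have $|\Xi|\le1$, and $\P\{\|Q_0\|>L\sqrt n\}\le C/L+o(1)$ by \eqref{tight}. So \eqref{truncated} yields
$$
|f_{k,W}(z)-f_{k,W}(0)|\le C_W\big(T^{-1/4}+T/L+\tau T(L+T)\big)+o(1).
$$
Choose $T$, then $L$, then $\tau$.
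\end{proof}

\begin{proof}[Proof of Theorem~\ref{flat}]
\emph{Step 1: a weight that counts each eigenvalue once.}
Let $\chi:(0,\infty)\to[0,1]$ be continuous, compactly supported, and equal to $1$ on $[c_1^2/2,1/c_0]$. By Lemma~\ref{spread}, every incompressible $v$ satisfies
$$m(v):=\sum_jv_j^2\chi(nv_j^2)\ge c_*:=c_0c_1^4/4 .$$
For $y>0$ and a probability measure $\mu$ on $\R$, define
$$
W_*(y,\mu)=\frac{\chi(1/y)}{\max\big\{c_*,\ \int(x^2/y)\chi(x^2/y)\,d\mu(x)\big\}} .
$$
Put $W_*(0,\mu)=0$ and $W_*(V)=W_*(y(V),\mu_V)$.

If $V=V^{(k)}(v)$ and $y=y(V)$, then $nv_k^2=1/(y+1/n)$ and $nv_j^2=V_j^2/(y+1/n)$ for $j\ne k$. Both $\chi(nv_k^2)$ and $W_*(V)$ vanish unless $y$ lies in a fixed compact subset of $(0,\infty)$. By uniform continuity, $W_*(V)=\chi(nv_k^2)/m(v)+o(1)$ uniformly in $k$ and in incompressible $v$. Thus, uniformly over such $v$,
\begin{equation}\label{once}
\sum_kv_k^2\,W_*(V^{(k)}(v))=1+o(1).
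\end{equation}

\emph{Step 2: approximation by standard weights.}
Let $\mathcal X$ be the set of pairs $(y,\mu)$ where $y\ge0$ and $\mu$ is a symmetric probability measure with $\int x^2d\mu\le2y$. It contains all pairs $(y(V),\mu_V)$. With the weak topology on measures, the subsets $\{y\le y_1\}$ are compact, so $\mathcal X$ is locally compact.

The functions $e^{-ay}\prod_{l=1}^r\int\cos(\theta_lx)\,d\mu(x)$, with $a>0$ and $r\ge0$, span a subalgebra of $C_0(\mathcal X)$. It separates points and vanishes nowhere, so it is dense by the Stone--Weierstrass theorem. The function $W_*/(ye^{-y})$, extended by zero at $y=0$, is continuous and compactly supported. Hence there is a finite linear combination $W$ of standard weights, independent of $n$, such that
\begin{equation}\label{approx}
|W_*(V)-W(V)|\le\kappa\,w(V)\qquad\text{for all }V .
\end{equation}

\emph{Step 3: conclusion.}
Let $\Delta\subseteq[-1,1]$. Sum \eqref{once} over the eigenvalues in $\Delta$ on the event $\UU$, and replace $W_*$ by $W$. The error is controlled by \eqref{approx}, \eqref{key} and Theorem~\ref{wegner}. The event $\UU^c$ contributes at most $C_Wn\P(\UU^c)$. By Lemma~\ref{averaging},
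$$
\Big|\E N_{\widetilde A}(\Delta)-\frac1{\sqrt n}\sum_k\int_\Delta f_{k,W}(z)\,dz\Big|
\le(C\kappa+o(1))\sqrt n\,|\Delta|+C_We^{-c'n},
$$
where $C$ and $c'$ depend only on $p$ and $K$.

If $\|\widetilde A-A\|\le\delta^{1/2}$, then $|N_A(\Delta)-N_{\widetilde A}(\Delta)|$ is at most the number of eigenvalues of $A$ within $\delta^{1/2}$ of the endpoints of $\Delta$. By \eqref{close} and Theorem~\ref{wegner}, we may therefore replace $\widetilde A$ by $A$ in the last display, after decreasing $c'$.

Take $c=c'/2$, and apply Lemma~\ref{equi} to each of the finitely many standard weights in $W$. For small $\tau$, all intervals in the theorem satisfy
$$
\Big|\frac{\E N_A(\Delta)}{\sqrt n\,|\Delta|}-\frac1n\sum_kf_{k,W}(0)\Big|\le C\kappa+o(1).
$$
Since $\kappa$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Proof of Theorem~\ref{sharp}}

We use the case $k=1$ of Aggarwal's theorem on the universality of correlation functions at fixed energy \cite{Aggarwal}. It applies to real symmetric matrices with independent centered entries of unit variance and bounded moments of some order greater than $2$. Combined with the convergence of the GOE one-point function to $\rsc$ in the bulk \cite{Mehta}, it states that for fixed $E\in(-2,2)$ and every smooth compactly supported $\phi$,
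\begin{equation}\label{universality}
\E\sum_k\phi\big(\sqrt n(\lambda_k(H)-E\sqrt n)\big)\longrightarrow\rsc(E)\int_\R\phi .
\end{equation}

Let $N(\e)$ be the number of eigenvalues of $H$ within $\e n^{-1/2}$ of $E\sqrt n$. Fix $\e_1=1/(2\rsc(E))$. By \eqref{universality} and monotonicity in $\e$, we have $\E N(\e)\to2\rsc(E)\e$ uniformly on $[0,\e_1]$.

A constant multiple of $H-E\sqrt n$ satisfies the assumptions of Theorems~\ref{wegner} and \ref{flat}. Given $\kappa>0$, Theorem~\ref{flat} provides $\tau\in(0,\e_1)$ such that, for large $n$,
$$
\Big|\frac{\E N(\e)}{2\e}-\frac{\E N(\tau)}{2\tau}\Big|\le\kappa\qquad(e^{-cn}\le\e\le\tau).
$$
Here $c$ does not depend on $\kappa$. For $\e<e^{-cn}$, Theorem~\ref{wegner} gives $\E N(\e)\le Ce^{-cn}$ after decreasing $c$. Together, these three facts show that
$$
|\E N(\e)-2\rsc(E)\e|\le o(1)\,\e+Ce^{-cn}\qquad\text{uniformly in }\e\in[0,\e_1].
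$$
Finally,
$$
\E N(\e)-\E\big[N(\e)\one_{\{N(\e)\ge2\}}\big]\le P_n(\e)\le\E N(\e).
$$
This proves the upper bound for $\e\le\e_1$, and for larger $\e$ it is trivial. The lower bound follows from the second part of Theorem~\ref{wegner} when $\e$ is below a small constant. For the remaining $\e$ it is trivial once $C$ is large. \qed

\end{document}
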